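\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\rk}{\operatorname{rk}}
\begin{document}

\begin{center}{\Large\bf GENERIC SINGULARITIES\\[.5ex]
OF ARBITRARY MULTIPLICITY}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent Summary

\noindent{\em Alexander and Hirschowitz proved that general double points of
$\PP^n$ impose the expected number of conditions on forms of degree $d\ge5$,
whatever $n$ may be. We treat points of arbitrary multiplicities $\le m$, in
characteristic zero. For each $m$, we show that the number of conditions is
the expected one for all but finitely many pairs $(n,d)$ with $d\ge 2m-1$
(theorem A). The bound $2m-1$ cannot be lowered. In the plane, we show that
$r\ge36$ general points of equal multiplicity give no exception at all
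(theorem B). This is the homogeneous Harbourne--Hirschowitz conjecture for
$r\ge 36$.}

\section{Introduction}

\noindent{\bf Theorem A.} {\em For each $m\ge2$ there is an integer $n_0(m)$
with the following property. Let $p_1,\dots,p_r$ be general points of $\PP^n$
over an algebraically closed field of characteristic zero, and let
$1\le m_i\le m$. The forms of degree $d$ with multiplicity at least $m_i$ at
each $p_i$ make up a vector space of the expected dimension
$$\max\Big(0,\ \binom{n+d}{n}-\sum_i\binom{n+m_i-1}{n}\Big)$$
in each of the following cases:

(i) $d\ge 2m-1$ and $n\ge n_0(m)$;

(ii) $d\ge 2000\,m^{10}$ and $n$ is arbitrary.

\noindent In particular, only finitely many pairs $(n,d)$ with $d\ge2m-1$
admit an exception.}

\medskip
\noindent{\bf Theorem B.} {\em Over the same field, let $r\ge36$. For all $m$
and $d$, the forms of degree $d$ on $\PP^2$ with multiplicity at least $m$ at
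$r$ general points make up a vector space of dimension
$\max\big(0,\binom{d+2}2-r\binom{m+1}2\big)$.}

\medskip
Here is the plan of the proof of theorem A. In \S2 we reduce it to two
vanishing statements. In the Horace method, one specialises points into a
subspace, obtains a trace problem and a residual problem, and treats both by
induction. We specialise only once, and there are no initial cases to check.
The stationarity argument of Blomenhofer and Casarotti [BC1], [BC2], which goes
back to \AA dlandsvik, solves each of the two problems unless the number of
conditions is close to the number of unknowns (lemma \ref{approx}). The main
point is that this margin can be removed (proposition \ref{adjust}). For this
one needs many pairs of schemes which differ by an irreducible representation,
with the sizes of the differences decreasing gradually to one. We produce such
pairs, in the trace and the residual at once, by a weighted form (lemma
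\ref{horace}) of the differential Horace lemma of [AH3]. The weights bring the
ratio of successive sizes down from $n$ to $\sqrt n$, and this is what allows
us to reach $d=2m-1$.

Theorem B is proved independently in \S\S6--7. We let the points collide in
fours, following \'Evain [E1], and use a transversality argument as in [CM].
This traps the problem between two others. One yields to the Kawamata--Viehweg
theorem and the other to an inequality of Nagata type. Both need a certain
class to be nef, which we prove by the method of OpenAI's proof of Nagata's
conjecture [O] (see the accounts [T] and [I]).

The bound in (i) is sharp. If $m\le d\le 2m-2$, two points of multiplicity $m$
impose dependent conditions on the line joining them, and so give an exception
for every large $n$. For $m=2$, theorem A is contained in [AH1] and [AH2],
where the exceptions are also listed. For higher multiplicities, [AH3] gives
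the expected dimension above a degree which depends on both $m$ and $n$. We
know of no earlier bound independent of $n$, even for triple points. By the
duality of [EI], (i) shows that $e$-th powers of general linear forms in
sufficiently many variables have the Hilbert function predicted by Fr\"oberg
and Iarrobino up to degree $2e-1$. This strengthens, in characteristic zero,
the corresponding theorem of Boij, Dannetun and Lundqvist [BDL] on general
forms of degree $e$.

For $r\ge10$, the conclusion of theorem B was known when $m\le42$ [D], when $r$
is a square (see [E2], [R]), and when $r\ge4m^2$ [R]. We use this last result.
Nagata's inequality and Kawamata--Viehweg vanishing, applied directly, leave
open the degrees between $m\sqrt r$ and $(m+1)\sqrt r-3$.

Two questions remain open here. We have not computed $n_0(m)$ or listed the
exceptions, and one expects that (ii) can be replaced by a bound linear in $m$.
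In the plane, the homogeneous conjecture is left unsettled for the 24
non-square values of $r$ between 10 and 35.

\section{A reformulation of theorem A}

Both theorems concern the generic rank of a matrix of polynomials with integer
coefficients, so we work over $\CC$. The case $n=1$ is Hermite interpolation,
and we suppose $n\ge2$. Let $S_d$ be the space of forms of degree $d$, and put
$$N=\dim S_d,\qquad \ell_\nu=\binom{n+\nu-1}{n},\qquad \ell=\ell_m,\qquad
N_e=\binom{n-1+e}{n-1},$$
with $N_e=0$ for $e<0$. A point of multiplicity $\nu$ has degree $\ell_\nu$.
We call a general union $Y$ of points of multiplicities $\le m$ {\em critical}
if $N\le\deg Y<N+\ell$.

\begin{prop}\label{low}
Fix $m\ge2$ and $d\ge2m-1$. If $n$ is large enough, no nonzero form of degree
$d$ vanishes on a critical union.
\end{prop}

\begin{prop}\label{high}
If $m\ge2$, $d\ge2m$ and $N_{d-m}\ge(8m)^4\ell^3$, no nonzero form of degree
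$d$ vanishes on a critical union.
\end{prop}

\begin{proof}[Proof of theorem A]
A union of degree $\ge N$ contains a critical one. A union of degree $<N$ can
be completed by simple points to one of degree $N$. So it is enough to treat
critical unions.

For $d\ge4m$ we have $N_{d-m}\ge N_{3m}$. This grows like $n^{3m}$, whereas
$\ell^3$ grows like $n^{3m-3}$. Hence for $n$ large, \ref{high} applies to all
$d\ge4m$ at once. The finitely many remaining degrees are covered by
\ref{low}. This gives (i).

Let $d\ge2000m^{10}$. The inequality of \ref{high} holds for $n=2$, where
$\ell\le3m^2/4$. On passing from $n$ to $n+1$, its left side is multiplied by
$1+(d-m)/n$ and its right side by
$(1+\frac{m-1}{n+1})^3\le1+\frac{m^3-1}{n+1}$. So it holds for all $n$, which
gives (ii).
\end{proof}

\section{Preliminaries}

\subsection*{Translating}

Let $G$ be a connected linear algebraic group and $V$ a $G$-module of dimension
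$v$. Fix a list of subspaces $T_1,\dots,T_s$ of $V^*$, called {\em types}, and
a positive integer $\Lambda\ge\sum\dim T_i$. Zero subspaces and repetitions are
allowed.

A {\em configuration} for $a\in\mathbb N^s$ consists of $a_i$ general
$G$-translates of $T_i$ for each $i$. These are its {\em members}, and $W(a)$
denotes their sum. Put $\deg a=\sum a_i\dim T_i$. We say that $a$ is {\em
independent} if $\dim W(a)=\deg a$, that it {\em spans} if $W(a)=V^*$, and that
it has {\em maximal rank} in either case. For $t\in\mathbb Z$, let $a^t$ have
entries $\max(a_i+t,0)$, so that $|\deg a^t-\deg a|\le|t|\Lambda$.

Given subspaces $B\subset C$ of $V^*$, put
$$J(a)=C\cap(B+W(a)),\qquad j(a)=\dim J(a)/B .$$
The function $j$ is nondecreasing in $a$. The next two lemmas adapt the
stationarity argument of [BC1], [BC2].

\begin{lem}\label{stat}
If $j(a^t)=j(a^{t+1})$, then $J(a^t)$ is the same for all general
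configurations. In particular it is stable under every $g\in G$ which preserves
$B$ and $C$.
\end{lem}

\begin{proof}
Every type present in $a^t$ occurs once more in $a^{t+1}$. So adding a general
member of such a type leaves $J(a^t)$ unchanged. By symmetry, so does replacing
a member by a new general one. Thus $J(a^t)$, as a rational map from a power of
$G$ to a Grassmannian, depends on none of its variables. Translating the whole
configuration by $g$ gives the last assertion.
\end{proof}

For a submodule $M\subset V$, let $\rk_MT$ be the dimension of the image of $T$
in $M^*$. We call $a$ {\em semistable} if, for every submodule $M$,
$$\dim V/M+\sum a_i\rk_MT_i\ \ge\ \min(\deg a,v).$$
For a given $M$, this follows from either of the inequalities
\begin{gather}
\sum a_i\rk_MT_i\ge\dim M,\label{s1}\\
\sum a_i(\dim T_i-\rk_MT_i)\le\dim V/M.\label{s2}
\end{gather}
If $V$ is irreducible, every $a$ is semistable.

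\begin{lem}\label{approx}
If $a^t$ is semistable for $|t|\le\Lambda$ and $|\deg a-v|\ge\Lambda^2$, then
$a$ has maximal rank.
\end{lem}

\begin{proof}
The sum of the dimensions of the spaces $T_i\cap W(a^t)$ is nondecreasing in
$t$ and lies between $0$ and $\Lambda$. So among any $\Lambda+1$ consecutive
integers there is a $t$ such that none of these dimensions changes from $t$ to
$t+1$. Choose such a $t$ in $[0,\Lambda]$ if $\deg a<v$, and in $[-\Lambda,0]$
otherwise. Put $b=a^t$.

By \ref{stat}, $J_i=T_i\cap W(b)$ is a fixed subspace contained in the general
$W(b)$. Each translate of $J_i$ is then also contained in the general $W(b)$.
So $W(b)$ contains the submodule $U\subset V^*$ generated by the $J_i$.
A member $gT_i$ meets the sum of $U$ and the other members inside $gJ_i\subset
U$, because that sum is contained in $W(b)$ for the configuration in which
$gT_i$ is replaced by a new general translate. Hence the images of the members
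in $V^*/U$ are in direct sum. With $M=U^\perp$ we get
$$\dim W(b)=\dim V/M+\sum b_i\rk_MT_i\ge\min(\deg b,v).$$
If $\deg a<v$, then $\deg b\le v$, so $b\ge a$ is independent. Otherwise
$\deg b\ge v$, so $b\le a$ spans.
\end{proof}

\subsection*{Adjusting}

Suppose now that the list of types contains $q$ {\em marked} pairs
$B_\alpha\subset C_\alpha$, $1\le\alpha\le q$, such that $C_\alpha/B_\alpha$ is
irreducible under a subgroup of $G$ preserving both spaces. Put
$c_\alpha=\dim C_\alpha/B_\alpha$ and $c_0=\Lambda$. Suppose that, for some
integer $\rho\ge1$,
\begin{equation}\label{chain}
c_q=1,\qquad c_{\alpha-1}\le\rho\,c_\alpha\quad(1\le\alpha\le q).
\end{equation}
The {\em distance} from $a$ to $b$ is $\max|a_i-b_i|/\rho_i$, where
$\rho_i=\rho$ for marked types and $\rho_i=1$ for the others.

\begin{prop}\label{adjust}
Put $\delta=10(q+2)\Lambda$. Suppose that $a_i\ge\rho\delta$ for every marked
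type, and that every $b$ within distance $\delta$ of $a$ is semistable. Then
$a$ has maximal rank.
\end{prop}

\begin{proof}
Consider a marked pair $B\subset C$, with $c=\dim C/B$ and with its function
$j$. Let $b[i]$ be obtained from $b$ by changing $i$ members from type $B$ to
type $C$ (the reverse if $i<0$). Let $b-B$ and $b-C$ be obtained by removing
one member of the type indicated. We make two observations.

(a) {\em If $j(b-C)=0$ and $b[-i]$ is independent for some $i\ge0$, then $b$ is
independent.} Indeed, in a linear relation among the members of $b$, the
component in each member $gC$ lies in $gB$.

(b) {\em If $j(b-B)=c$ and $b[i]$ spans for some $i\ge0$, then $b$ spans.}
Indeed, $W(b)$ contains $gC$ for each member $gB$.

We prove the following by induction on $\alpha=0,\dots,q$.

\smallskip\noindent
$(*_\alpha)$ {\em If $b$ is within distance $\delta-10(\alpha+1)\Lambda$ of $a$
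and $|\deg b-v|\ge3c_\alpha\Lambda$, then $b$ has maximal rank.}
\smallskip

Lemma \ref{approx} gives $(*_0)$. For $\alpha\ge1$ use the pair
$B_\alpha\subset C_\alpha$, and put $I=8\rho\Lambda$. By $(*_{\alpha-1})$ we
may suppose $|\deg b-v|<3c_{\alpha-1}\Lambda$. Let $|t|\le c+1$, and note that
$c+1\le2c\le2\Lambda$. The vectors $b^t[\pm I]$ are within distance $10\Lambda$
of $b$, so their marked entries are positive. Their degrees lie on either side
of $v$, and differ from $v$ by at least
$$8\rho c\Lambda-2c\Lambda-3c_{\alpha-1}\Lambda\ge3c_{\alpha-1}\Lambda .$$
By $(*_{\alpha-1})$, $b^t[-I]$ is independent and $b^t[I]$ spans.

Choose $t$ with $j(b^t)=j(b^{t+1})$, in $[0,c]$ if $\deg b<v$ and in
$[-c-1,-1]$ otherwise. By \ref{stat} and irreducibility, $j(b^t)$ is $0$ or
$c$. If it is $0$, then $b^t$ is independent by (a). If it is $c$, then
$b^{t+1}$ spans by (b), since $b^{t+1}-B\ge b^t$. Now
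$(c+1)\Lambda<3c\Lambda$, so the degrees of $b^t$ and $b^{t+1}$ lie strictly on
the same side of $v$ as $\deg b$. If $\deg b<v$, it follows that $b^t\ge b$ is
independent. If $\deg b>v$, it follows that $b^{t+1}\le b$ spans. This proves
$(*_\alpha)$.

Finally use the last pair, for which $c=1$. By $(*_q)$ we may suppose
$|\deg a-v|<3\Lambda$, and then $(*_q)$ shows that $a[-I]$ is independent and
that $a[I]$ spans. If $j(a-C)=0$, then $a$ is independent by (a). Otherwise
$j(a[-1]-B)=j(a-C)=1$, so $a[-1]$ spans by (b), and hence so does $a$.
\end{proof}

\subsection*{The differential method with weights}

Let $d\ge2m-1$. Divide the coordinates into three groups $x_0,\dots,x_p$;
$y_1,\dots,y_k$; $z_1,\dots,z_{k'}$, with $k\ge0$ and $p,k'\ge1$. Let $L$ be
the subspace $z=0$, and put $G_0=GL_{p+1}\times GL_k\times GL_{k'}$. Let
$V_{ij}\subset S_d$ consist of the forms of degree $i$ in $y$ and $j$ in $z$.
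The nonzero $V_{ij}$ are pairwise non-isomorphic irreducible $G_0$-modules. Put
$$V''=\bigoplus_iV_{i0},\qquad V'=\bigoplus_{j\ge1}V_{ij},$$
and write $f=f''+f'$ accordingly. We work in the chart $x_0=1$, with origin
$o$. A monomial will also stand for the linear form on $S_d$ which gives its
coefficient.

For $\nu\le m$, let $\Delta_\nu$ be the set of monomials of degree $<\nu$ in
$x_1,\dots,x_p$ and $y$. A {\em slice} of $\Delta_\nu$ consists of the
monomials $u$ with given $\deg u$ and given $\deg_yu$. We order the slices by
increasing $\deg u$ and then by decreasing $\deg_yu$. A {\em cut} is the union
$\Gamma$ of an initial segment of slices. The first two cuts are $\emptyset$
and $\{1\}$. We define four kinds of subspace.
\begin{itemize}
\item $T_\Gamma\subset V''^*$ is spanned by $\Gamma$.
\item $R_{\nu,\Gamma}\subset V'^*$ is spanned by the monomials of degree $<\nu$
which involve some $z_i$, together with the {\em lifted} monomials
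$uz_1^{\nu-\deg u}$, $u\in\Delta_\nu\setminus\Gamma$.
\item $P_\nu\subset V''^*$ is spanned by the conditions for multiplicity $\nu$
at the point $y_1=1$ of $L$.
\item $Q_\nu\subset V'^*$ is spanned by the conditions for multiplicity $\nu$
at the point $y_1=z_1=1$.
\end{itemize}
Here the other affine coordinates are zero, and $y_1$ is omitted if $k=0$.

Each point of a union $Y$ will be declared free, ordinary, or special with a
cut $\Gamma$. If its multiplicity is $\nu$, it receives a trace and a residual
as follows.
$$\begin{array}{l|ccc}
&\text{free}&\text{ordinary}&\text{special}\\ \hline
\text{trace}&0&P_\nu&T_\Gamma\\
\text{residual}&Q_\nu&R_{\nu,\Delta_\nu}&R_{\nu,\Gamma}
\end{array}$$
In each column the two dimensions add up to $\ell_\nu$.

\begin{lem}\label{horace}
If general $G_0$-translates of the traces span $V''^*$, and general
$G_0$-translates of the residuals span $V'^*$, then no nonzero form of degree
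$d$ vanishes on the general union $Y$.
\end{lem}

\begin{proof}
Choose one $g\in G_0$ for each point, so that both hypotheses hold for the
translates by these elements. Put $A=md$, and for $\epsilon>0$ put
$$\Phi_\epsilon f=\epsilon^Af''(x,y/\epsilon)+f'.$$
This automorphism of $S_d$ commutes with $G_0$. Since $A>m(m-1)$, the number
$(A-\deg_yu)/(\nu-\deg u)$ increases strictly from each slice of $\Delta_\nu$
to the next. So for each cut $\Gamma$ there is a $\sigma>0$ such that this
number is $<\sigma$ on $\Gamma$ and $>\sigma$ off $\Gamma$.

Place each point at the translate, by its element $g$, of the following point:
$y_1=z_1=1$ if it is free; $y_1=\epsilon$ if it is ordinary;
$z_1=\tau=\epsilon^\sigma$ if it is special. If the conclusion were false, then
by semicontinuity there would be forms $f_\epsilon$ of norm one such that
$\Phi_\epsilon f_\epsilon$ has the required multiplicities at these points. Let
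$f\ne0$ be the limit of $f_\epsilon$ along a sequence $\epsilon\to0$. We show
that the trace and the residual of every point annihilate $f$, which is a
contradiction. In treating a given point we may take $g=1$.

For a free point, it is enough to note that $\Phi_\epsilon f_\epsilon\to f'$,
as $A>d$. An ordinary point lies on $L$, so both summands of
$\Phi_\epsilon f_\epsilon$ have multiplicity $\ge\nu$ there. Hence $f''$ has
multiplicity $\ge\nu$ at $y_1=1$, and $f'$ has multiplicity $\ge\nu$ at $o$.

For a special point, let $u$ be a monomial of degree $\nu-h<\nu$ not involving
$z_1$, and let $c_e$ be the coefficient of $uz_1^e$ in $f_\epsilon$. The
coefficient of $u$ in $\Phi_\epsilon f_\epsilon$ is the polynomial
$$\epsilon^wc_0+c_1z_1+c_2z_1^2+\cdots,$$
where $w=A-\deg_yu$ if $u\in\Delta_\nu$, and $w=0$ otherwise. It is divisible
by $(z_1-\tau)^h$, and the quotient has bounded coefficients. Therefore
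$c_e\to0$ for $1\le e<h$, and
$$\epsilon^wc_0=(-\tau)^h\,(c_h+O(\tau)).$$
If $w<\sigma h$, this gives $c_0\to0$. If $w>\sigma h$, which happens exactly
for $u\in\Delta_\nu\setminus\Gamma$, it gives $c_h\to0$. These are the
conditions $T_\Gamma$ and $R_{\nu,\Gamma}$.
\end{proof}

\noindent{\bf Remark.} Letting $y_1\to0$ shows that $T_{\Delta_\nu}$ is a limit
of translates of $P_\nu$. Letting $y_1\to0$ and then $z_1\to0$ shows that
$R_{\nu,\emptyset}$ is a limit of translates of $Q_\nu$. Indeed, the last
calculation applies with $f''_\epsilon=0$, and both spaces have dimension
$\ell_\nu$.

\section{Proof of \ref{low}}

Here $m$ and $d$ are fixed and $n\to\infty$. All estimates are uniform in the
critical union $Y$. Take
$$k=\lfloor n^{1/2}\rfloor,\qquad k'=\lfloor n^{2/3}\rfloor,\qquad
\kappa=k/n,\qquad\lambda=k'/n,\qquad G=G_0 .$$
Write $(d)_s=d(d-1)\cdots(d-s+1)$ and $\omega_{ij}=\kappa^i\lambda^j/(i!\,j!)$.
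Then
\begin{equation}\label{dims}
\dim V_{ij}\sim(d)_{i+j}\,\omega_{ij}N,\qquad\dim V'\sim d\lambda N .
\end{equation}
Similarly, the number of monomials of degree $<\nu$ with degree $i$ in $y$ and
$j$ in $z$ is $(1+o(1))(\nu-1)_{i+j}\,\omega_{ij}\ell_\nu$. In particular
\begin{equation}\label{tail}
\dim R_{\nu,\Delta_\nu}\le(m-1+o(1))\lambda\ell_\nu .
\end{equation}

Choose $\mu$ such that the points of multiplicity $\mu$ have total degree at
least $N/m$. There are $q=2\mu-1$ slices of $\Delta_\mu$ with $\deg_yu\le1$.
Their sizes have the orders $n^{\mu-1},n^{\mu-3/2},\dots,n^{1/2},1$, and the
last of them is $\{1\}$. Each is the difference of two cuts
$\Gamma^-\subset\Gamma^+$. We mark the pairs
$$T_{\Gamma^-}\subset T_{\Gamma^+}\ \text{ for }V'',\qquad
R_{\mu,\Gamma^+}\subset R_{\mu,\Gamma^-}\ \text{ for }V'.$$
The group $GL_p\times GL_k$ preserves these spaces. Each quotient is the dual
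of a tensor product of two symmetric powers, so it is irreducible. The unmarked
types are the $P_\nu$ for $V''$, and the $Q_\nu$ and $R_{\nu,\Delta_\nu}$ for
$V'$. For both modules, (\ref{chain}) holds with $\Lambda$ of order $n^{m-1}$
and $\rho$ of order $n^{m-\mu+1/2}$. Since $d\ge2m-1$, the order of $\lambda N$
is at least $n^{2m-4/3}$. Hence
\begin{equation}\label{few}
\rho\delta\ell_\mu+\delta\ell=O(n^{2m-3/2})=o(\lambda N).
\end{equation}

For each of the $2q$ cuts, declare $\rho\delta$ points of multiplicity $\mu$
special with that cut. Keep $\ell$ further points of multiplicity $\mu$ in
reserve. By (\ref{few}) there are enough points to do this. If all the
remaining points were ordinary, then by (\ref{tail}) their traces would have
total dimension at least $N-(m-1+o(1))\lambda N$, which exceeds $\dim V''$. So
we can declare them ordinary one at a time, stopping when the total dimension
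of all the traces is $\dim V''-e$ with $0\le e<\ell$. The rest are declared
free. Finally, $e$ of the reserved points become special with the cut $\{1\}$,
and the others with the cut $\emptyset$.

The traces now form a vector $a''$ of degree $\dim V''$. The residuals form a
vector $a'$ with $\dim V'\le\deg a'<\dim V'+\ell$. By \ref{adjust} and
\ref{horace}, the following accounting lemma completes the proof of \ref{low}.

\begin{lem}
For $n$ large, every $b$ within distance $\delta$ of $a''$ or of $a'$ is
semistable.
\end{lem}

\begin{proof}
Give the {\em mass} $\ell_\nu$ to a member of multiplicity $\nu$. By
(\ref{few}), the members of marked type have total mass $o(\lambda N)$, and
passing to $b$ changes the total mass of each type by $o(\lambda N)$. With
(\ref{dims}) and (\ref{tail}), this gives the following bounds for $b$.
\begin{itemize}
\item[(a)] The total mass is at most $(1+o(1))N$.
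\item[(b)] For $V''$, the members $P_\nu$ have total mass at least $N/2$.
\item[(c)] For $V'$, the members $Q_\nu$ have total mass at least
$(d-m+1-o(1))\lambda N\ge\lambda N$. Together with the marked members, they
have mass at most $(d+o(1))\lambda N$.
\end{itemize}
A submodule $M$ is a sum of pieces $V_{ij}$, and we may suppose $M\neq0$. Call
$V_{00}\subset V''$ and $V_{01}\subset V'$ the {\em main} pieces.

\smallskip\noindent
Case (1). $M$ does not contain the main piece.

Let $V_{ij}$ be a piece of $M$ of largest dimension, so that
$\dim M=O(\kappa^i\lambda^jN)$. On setting $x_0=y_1=z_1=1$, the space $V_{ij}$
becomes that of all polynomials of degrees at most $(d-i-j,i,j)$ in the three
groups of remaining variables. So the rank on $M$ of $P_\nu$ or $Q_\nu$ is at
least the number of such monomials of total degree $\nu-1$.

To get from $(d-i-j,i,j)$ to total degree $\nu-1$ we must subtract
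$d-\nu+1\ge2$ units. We take them from $i$ and $j$ first. For $V''$ we have
$i\ge1$, and for $V'$ we have $i+j\ge2$. Since $\kappa\le\lambda$, there is a
constant $\gamma>0$ such that, respectively,
$$\rk_MP_\nu\ge\gamma\,\ell_\nu\kappa^i\lambda^{-1},\qquad
\rk_MQ_\nu\ge\gamma\,\ell_\nu\kappa^i\lambda^{j-2}.$$
By (b) or (c), the sum of the ranks is at least
$\frac12\gamma\kappa^i\lambda^{j-1}N$. As $\lambda\to0$, (\ref{s1}) holds.

\smallskip\noindent
Case (2). $M$ contains the main piece.

Replace $P_\nu$ by $T_{\Delta_\nu}$ and $Q_\nu$ by $R_{\nu,\emptyset}$. By the
remark after \ref{horace}, this can only lower the ranks on $M$. All the types
are now spanned by monomials. To prove (\ref{s2}), it is enough to show, for
each piece $V_{ij}$ other than the main one, that the members together have at
most $\dim V_{ij}$ monomials in that piece.

By (a), the monomials which are not lifted number at most
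$$(1+o(1))(m-1)_{i+j}\,\omega_{ij}N\le(2^{-i-j}+o(1))\dim V_{ij}.$$
This settles $V''$. For $V'$ we have $2^{-i-j}\le1/4$, and it remains to count
the lifted monomials. They come from the members considered in (c). If
$j\ge2$, a member has $O(\ell_\nu\kappa^in^{1-j})$ of them, and the total is
$O((\lambda n)^{1-j}\dim V_{ij})=o(\dim V_{ij})$. If $j=1$, then $i\ge1$, and
the total is at most
$$(d+o(1))\lambda N\,(m-1)_i\,\omega_{i0}
=\Big(\frac{(m-1)_i}{(d-1)_i}+o(1)\Big)\dim V_{i1}
\le\big(\tfrac12+o(1)\big)\dim V_{i1}.$$
Altogether we have at most $(\frac34+o(1))\dim V_{ij}$ monomials.
\end{proof}

\section{Proof of \ref{high}}

Take $k=0$ and $k'=1$, so that $L$ is the hyperplane $z=0$ and $\dim V''=N_d$.
Choose $\mu$ as in \S4. We mark only the pairs given by the cuts $\emptyset$
and $\{1\}$, and keep the same unmarked types. We may take
$$q=1,\qquad\Lambda=\rho=3m\ell,\qquad K=\rho\delta=30\Lambda^2 .$$
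The hypothesis of \ref{high} implies
\begin{equation}\label{room}
N_{d-m}\ge4mK\Lambda .
\end{equation}
There are thus at least $3K$ points of multiplicity $\mu$. Declare $K$ of them
special with each of the two cuts, and reserve $\ell$ more. All these points
have total degree at most $3K\ell\le K\Lambda$. Since
$\dim P_\nu=n\ell_\nu/(n+\nu-1)$, the remaining points, if ordinary, would have
traces of total dimension at least
$$\frac{nN}{n+m-1}-K\Lambda=N_d+\frac{d-m+1}{n+m-1}N_d-K\Lambda
\ge N_d+\tfrac12N_{d-1}-K\Lambda\ge N_d .$$
So we can finish the assignment as in \S4, with $\deg a''=\dim V''$ and
$\deg a'\ge\dim V'$. As $V''$ is irreducible, $a''$ spans by \ref{adjust}.

For $V'=zS_{d-1}$ we let $G$ be the whole stabiliser of $L$ in $GL_{n+1}$. This
does not change the general translates of the types. For $Q_\nu$ that is clear.
The other types express that $f/z$ lies in $\mathfrak m_o^{\nu-1}$,
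$\mathfrak m_o^\mu$ or $\mathfrak m_o^\mu+(z^{\mu-1})$, so a translate is
determined by its point of $L$. By \ref{adjust} and \ref{horace}, it remains to
prove the following.

\begin{lem}
Every $b$ within distance $\delta$ of $a'$ is semistable.
\end{lem}

\begin{proof}
The nonzero submodules are the $M=z^hS_{d-h}$, $1\le h\le d$. We have
$\rk_MQ_\nu=\min(\ell_\nu,\dim M)$. If this equals $\dim M$ for some member,
then (\ref{s1}) holds. Otherwise the members $Q_\nu$ contribute nothing to the
left side of (\ref{s2}). The other types are spanned by monomials in the pieces
$V_{0j}$ with $1\le j\le m$. It is enough to show that these members together
have at most $N_{d-j}$ monomials in $V_{0j}$.

The special points contribute at most $K\Lambda$, and so do the members added
in passing from $a'$ to $b$. By (\ref{room}), these contributions add up to at
most $N_{d-j}/2m$. An ordinary point contributes $N_{\nu-1-j}$. Its trace has
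dimension $N_{\nu-1}$, and these dimensions add up to at most $N_d$. The ratio
$N_{e-1}/N_e=e/(n-1+e)$ increases with $e$, so
$$\frac{N_{\nu-1-j}}{N_{\nu-1}}\le\theta\,\frac{N_{d-j}}{N_d},\qquad
\text{where }\ \theta=\frac{m-1}{n+m-2}\cdot\frac{n+d-1}{d}.$$
The ordinary points therefore contribute at most $\theta N_{d-j}$. Finally
$$1-\theta=\frac{n-1}{n+m-2}\cdot\frac{d-m+1}{d}\ge\frac1{2m}.$$
This proves the lemma, and with it \ref{high}.
\end{proof}

\section{The plane}

The notation of \S\S2--5 is now dropped. Write $r=4K+e$ with
$e\in\{0,2,3,5\}$. We deduce theorem B from the following proposition, which is
proved in \S7.

\begin{prop}\label{nef}
Let $X$ be the blow-up of $\PP^2$ at $K+e$ very general points, with
exceptional curves $E_1,\dots,E_K,F_1,\dots,F_e$, and let $H$ be the class of a
line. If $r\ge36$, then $\mathcal N=\sqrt r\,H-2\sum E_i-\sum F_j$ is nef.
\end{prop}

\subsection*{Colliding}

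Fix $m$ and $d$. Let $h(c,i,j)$ be the dimension of the space of forms of
degree $d$ with multiplicity at least $m$ at $4c+e$ general points, $2m$ at $i$
others, and $2m+1$ at $j$ others.

\begin{lem}\label{collide}
$h(K,0,0)\le\max\big(h(0,K,0)-Km,\ h(0,0,K)\big)$.
\end{lem}

\begin{proof}
Let $U$ be the space which defines $h(c,i,j)$, and take a further general point
as origin. Let $A$ be the space of terms of degree $2m$ of those members of $U$
which have multiplicity $\ge2m$ there. Then $\dim A=h(c,i+1,j)-h(c,i,j+1)$.

For a pencil $\Pi$ of binary quadrics, the condition
$\dim(A\cap\operatorname{Sym}^m\Pi)\le\max(0,\dim A-m)$ is open. It holds for
$\Pi=\langle x^2,xy\rangle$ with $x$ general. Indeed,
$\operatorname{Sym}^m\Pi$ then consists of the forms vanishing to order $m$ at
a general point of $\PP^1$, and the Wronskian of $A$ is not zero. This pencil
is the limit of the pencils $\langle x^2,(x+\epsilon y)^2\rangle$. So, in
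suitable linear coordinates, the condition holds for
$\Pi=\langle x^2,y^2\rangle$.

A polynomial with multiplicity $\ge m$ at the four points $(\pm\tau,\pm\tau)$
lies in $(x^2-\tau^2,y^2-\tau^2)^m$. Since $\CC[x,y]$ is free over
$\CC[x^2,y^2]$, a limit of such polynomials as $\tau\to0$ lies in
$(x^2,y^2)^m$. Hence
$$h(c+1,i,j)\le\max\big(h(c,i+1,j)-m,\ h(c,i,j+1)\big).$$
By iteration, $h(K,0,0)$ is at most the maximum of $h(0,K-j,j)-(K-j)m$ for
$0\le j\le K$. This function of $j$ is convex, because raising a multiplicity
from $2m$ to $2m+1$ imposes no more conditions on a subspace than on the whole
space. So the maximum is attained at $j=0$ or at $j=K$.
\end{proof}

\subsection*{Proof of theorem B}

Ro\'e [R] proved that $r\ge4m^2$ general points of multiplicity $m$ have
maximal rank in every degree. So we suppose $36\le r<4m^2$, whence $m\ge4$. Put
$$\chi(d)=\binom{d+2}2-r\binom{m+1}2,\qquad w=\sqrt r\,(m+\tfrac12),\qquad
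\eta=d+3-w .$$

\begin{lem}\label{count}
If $\eta\le1$, then $\chi\le-2m$. If $\eta\le\frac34$, then $\chi\le-3m$. If
$\eta\le\frac12$, then $\chi\le-5m$.
\end{lem}

\begin{proof}
The number $s=w-r/4$ is a concave function of $\sqrt r$. It is at least $4m$
for $\sqrt r=6$ and for $\sqrt r=2m$, so $s\ge4m$. Also $w\ge6m+3$. We have
$$-2\chi=(\tfrac32-\eta)(2w-\tfrac32+\eta)-\tfrac14(r-1).$$
At $\eta=1,\frac34,\frac12$ this takes the values $s$,
$s+\frac w2-\frac5{16}$ and $s+w-\frac34$. These are at least $4m$, $6m$ and
$10m$. Since $\chi$ increases with $d$, the lemma follows.
\end{proof}

Let $d_1$ be the least degree with $\chi>0$. Emptiness passes to lower degrees
and independence to higher ones. So it is enough to prove that
$h(K,0,0)\le\max(0,\chi)$ for $d=d_1-1$ and $d=d_1$. By \ref{count}, $\eta>1$
for $d=d_1$, so $\eta>0$ in both degrees. We bound the two terms in
\ref{collide}.

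In both degrees $\chi(d-1)\le0$, which gives $d+\frac12<w$. Hence
$$\mathcal N\cdot\Big(dH-(2m+1)\sum E_i-m\sum F_j\Big)
=\sqrt r\,(d-w)+\frac e2<\frac{e-\sqrt r}2<0 ,$$
and so $h(0,0,K)=0$ by \ref{nef}.

Put $\gamma_0=0$, $\gamma_2=\frac12$, $\gamma_3=\frac34$, $\gamma_5=1$. Let
$e'$ be the largest element of $\{0,2,3,5\}$ with $e'\le e$ and
$\gamma_{e'}<\eta$. By \ref{count}, either $e'=e$ or $\chi+(e-e')m\le0$.
Consider
$$M=dH-2m\sum E_i-m\sum_{j\le e'}F_j-(m-1)\sum_{j>e'}F_j .$$
If $\omega_X$ is the canonical class, then
$$M-\omega_X=(m+\tfrac12)\mathcal N+(\eta-\gamma_{e'})H+Z,\qquad
Z=\gamma_{e'}H-\tfrac12\sum_{j\le e'}F_j+\tfrac12\sum_{j>e'}F_j .$$
The class $Z$ is effective. Apart from its last sum, it is zero, half the line
through two points, a quarter of the triangle through three points, or half the
conic through five points. Since $d+3>w>6m$, the class $M-\omega_X$ is positive
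on each of these curves, and it is positive on the $F_j$. It is therefore nef,
and it is big because $\eta>\gamma_{e'}$. By the Kawamata--Viehweg vanishing
theorem, $M$ has no higher cohomology. Thus
$$h(0,K,0)\le h^0(M)=\chi+Km+(e-e')m\le\max(0,\chi)+Km .$$
Theorem B now follows from \ref{collide}.\qed

\section{Proof of \ref{nef}}

The degeneration of a cubic and the compression below come from OpenAI's work,
as explained in [T] and [I]. The cutting is Dumnicki's [D]. We give the details
because two different multiplicities are involved.

It is enough to prove the following: {\em if $0<D<\mu\sqrt r$, no curve of
degree $D$ has multiplicity $\ge2\mu$ at $K$ general points and $\ge\mu$ at $e$
others.} Indeed, suppose $\mathcal N\cdot C<0$ for some curve $C$. As
$\mathcal N^2=0$, the class $\mathcal N-\epsilon C$ has positive square and
positive degree for small $\epsilon>0$. So $\mathcal N$ is big. It remains big
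when $\sqrt r$ is replaced by a slightly smaller rational number, and a
multiple of that class contradicts the statement.

We say that a list of multiplicities {\em kills} a finite dimensional space of
holomorphic functions of two variables if there are points at which no nonzero
member has those multiplicities. This is the nonvanishing of a minor. So if a
basis of $U_\tau$ converges locally uniformly to a basis of $U$, a list which
kills $U$ also kills $U_\tau$ for small $\tau$. A list kills a subset of
$\mathbb R^2$ if it kills the span of the Laurent monomials $x^iy^j$ with
$(i,j)$ in that subset. Let $\Delta(\alpha,\beta)$ be the triangle with
vertices $(0,0)$, $(\alpha,0)$, $(0,\beta)$.

\begin{lem}\label{compress}
Let $\Delta$ be a triangle of area $\alpha\beta/2$, whose image under some
primitive integral linear form has length $\alpha$. Then a list which kills
$\Delta(\alpha,\beta)$ kills $\Delta$.
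\end{lem}

\begin{proof}
After a monomial change of variables, the form is the first coordinate. The
longest vertical chord of $\Delta$ has length $\beta$. For $0\le j\le\beta$,
the chords of length $\ge j$ lie over an interval of length
$\alpha(1-j/\beta)$. Put $y=\exp(\tau Y)$ and let $\tau\to0$. The span of $h$
distinct powers of $y$ tends to the space of polynomials of degree $<h$ in $Y$.
So our space tends to one spanned by monomials $x^iY^j$, with $0\le j\le\beta$
and with at most $\alpha(1-j/\beta)+1$ values of $i$ for each $j$. The same
operation in $x$ brings all the exponents into $\Delta(\alpha,\beta)$.
\end{proof}

\begin{lem}\label{cut}
If $\beta<2\mu$, then $K$ multiplicities $2\mu$ together with $e$
multiplicities $\mu$ kill $\Delta(r\beta/4,\beta)$.
\end{lem}

\begin{proof}
For any $\beta>0$, a single multiplicity $\nu>\beta$ kills
$\Delta(\beta,\beta)$. We claim that if a list kills $\Delta(\alpha,\beta)$,
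then this list together with $\nu$ kills $\Delta(\alpha+\beta,\beta)$.

Divide the lattice points of the larger triangle according to the sign of
$\phi=i+j-\lfloor\beta\rfloor-\frac12$. The negative part is killed by $\nu$.
The positive part is sent into $\Delta(\alpha,\beta)$ by
$(i,j)\mapsto(i+j-\lceil\beta\rceil,j)$, so it is killed by the list. Divide
the coordinates of the points of the list by $\tau$, and keep the remaining
point fixed. If the claim were false, then for each $\tau$ there would be a
polynomial with all the multiplicities, which we write as
$\sum\tau^{\max(\phi,0)}c_{ij}x^iy^j$ with $\max|c_{ij}|=1$. Pass to a limit as
$\tau\to0$. The fixed point forces $c_{ij}=0$ on the negative part, and the
other points force $c_{ij}=0$ on the positive part. This contradiction proves
the claim.

The claim settles the case $e=0$. If $e\ge2$, it shows that $e$ multiplicities
$\mu$ kill $\Delta(e\beta/2,\beta/2)$. By \ref{compress}, applied with the form
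$2i+j$, they kill $\Delta(e\beta/4,\beta)$. Now apply the claim $K$ more times.
\end{proof}

Choose an irrational number $\alpha$ with $D\sqrt r/2<\alpha<\mu r/2$, and put
$\beta=4\alpha/r<2\mu$. Since $r\ge36$, we have $\alpha>3D$. Let $\Delta$ be
the triangle with vertices $(0,D/3)$, $(\alpha-3D,0)$ and $(\alpha,0)$. It has
area $D^2/2$ and horizontal extent $\alpha$. Moreover
$\Delta(\alpha,D^2/\alpha)\subset\Delta(r\beta/4,\beta)$. By the two lemmas,
our list of multiplicities kills $\Delta$.

For $0<q<1$, let $\Theta_h$ be the space of holomorphic functions on $\CC^*$
with $f(qx)=x^{-3h}f(x)$. These are the sections of the $h$-th power of a line
bundle of degree three on $\CC^*/q^{\mathbb Z}$. We have $\Theta_0=\CC$. For
$h\ge1$, a basis is given by the series
$$\sum_{i\equiv i_0\bmod 3h}q^{(i-3h/2)^2/6h}\,x^i,\qquad 0\le i_0<3h .$$
Put $\theta=\alpha/D-\frac32$ and substitute $x=q^{(3/2-\theta)/3}\xi$. Up to a
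factor independent of $i$, the coefficient of $\xi^i$ is
$q^{(i-h\theta)^2/6h}$. As $\theta$ is irrational, each series, suitably
normalised, tends as $q\to0$ to a single monomial $\xi^i$ with
$|i-h\theta|<3h/2$. For $h=D-3j$, this inequality places $(i,j)$ in $\Delta$.
Hence, for small $q$, our list kills
$$U=\bigoplus_{0\le j\le D/3}y^j\,\Theta_{D-3j},$$
say at the points $(x_s,y_s)$.

A basis of $\Theta_1$ gives a map $\vartheta:\CC^*\to\CC^3\setminus0$ which
parametrises a smooth cubic $F=0$. By the implicit function theorem, there is a
holomorphic map $\psi_s$ from a neighbourhood of $(x_s,0)$ to $\CC^3$ with
$\psi_s(x,0)=\vartheta(x)$ and $F(\psi_s(x,y))=y$. The forms of degree $D$ have
a basis of products $F^jP$, where for each $j$ the forms $P$ give a basis
modulo $F$ in degree $D-3j$. As $\tau\to0$,
$$\tau^{-j}(F^jP)(\psi_s(x,\tau y))\longrightarrow y^jP(\vartheta(x))$$
near $(x_s,y_s)$. The limits do not depend on $s$, and they are linearly
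independent elements of $U$. So for small $\tau$, no nonzero form of degree $D$
has the given multiplicities at the points $\psi_s(x_s,\tau y_s)$. By
semicontinuity, the same holds at general points.\qed

\begin{thebibliography}{BDL}

\bibitem[AH1]{AH1} J. Alexander, A. Hirschowitz: {\em Polynomial interpolation
in several variables.} J. Algebraic Geom. 4 (1995) 201--222.

\bibitem[AH2]{AH2} J. Alexander, A. Hirschowitz: {\em Generic hypersurface
singularities.} Proc. Indian Acad. Sci. Math. Sci. 107 (1997) 139--154.

\bibitem[AH3]{AH3} J. Alexander, A. Hirschowitz: {\em An asymptotic vanishing
theorem for generic unions of multiple points.} Invent. Math. 140 (2000)
303--325.

\bibitem[BC1]{BC1} A. Taveira Blomenhofer, A. Casarotti: {\em Nondefectivity of
invariant secant varieties.} arXiv:2312.12335.

\bibitem[BC2]{BC2} A. Blomenhofer, A. Casarotti: {\em On defectivity of joins,
reducible secants and Fr\"oberg's conjecture.} arXiv:2509.10443.

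\bibitem[BDL]{BDL} M. Boij, E. Dannetun, S. Lundqvist: {\em Independence of
generic forms and the Fr\"oberg conjecture.} arXiv:2605.03872.

\bibitem[CM]{CM} C. Ciliberto, R. Miranda: {\em Degenerations of planar linear
systems.} J. reine angew. Math. 501 (1998) 191--220.

\bibitem[D]{D} M. Dumnicki: {\em Cutting diagram method for systems of plane
curves with base points.} Ann. Polon. Math. 90 (2007) 131--143.

\bibitem[EI]{EI} J. Emsalem, A. Iarrobino: {\em Inverse system of a symbolic
power, I.} J. Algebra 174 (1995) 1080--1090.

\bibitem[E1]{E1} L. \'Evain: {\em La fonction de Hilbert de la r\'eunion de
$4^h$ gros points g\'en\'eriques de $\PP^2$ de m\^eme multiplicit\'e.}
J. Algebraic Geom. 8 (1999) 787--796.

\bibitem[E2]{E2} L. \'Evain: {\em Computing limit linear series with
infinitesimal methods.} arXiv:math/0407143.

\bibitem[I]{I} A. Ito: {\em Nagata's conjecture and multipoint Seshadri
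constants via Newton--Okounkov bodies.} arXiv:2612.12634.

\bibitem[O]{O} OpenAI: {\em Nagata's conjecture for plane curves} and {\em
Maximal Seshadri constants on arbitrary polarized surfaces.} Preprints,
September 2026, github.com/openai/math.

\bibitem[R]{R} J. Ro\'e: {\em Maximal rank for schemes of small multiplicity by
\'Evain's differential Horace method.} Trans. Amer. Math. Soc. 366 (2014)
857--874.

\bibitem[T]{T} J. Tevelev: {\em On OpenAI's proof of the Nagata conjecture.}
arXiv:2610.30050.

\end{thebibliography}
\end{document}
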